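\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\pf}{\noindent{\it Proof.}\ }

\begin{document}

\begin{center}
{\Large\bf CONTINUATION AND SINGULARITIES\\[4pt] OF THE TYPE IIA FLOW}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
{\footnotesize The Type IIA flow on a compact symplectic $6$-manifold is shown to continue as long as its Ricci curvature, weighted by $|\vp|^2$, has a lower bound which is integrable in time. No bound on $|\vp|$ or on the full curvature is assumed. This criterion is sharp. Solutions are constructed on a smooth quintic threefold, in the cohomology class of a Calabi-Yau structure, which become singular at a finite time $T$ although $|\vp|$, the Nijenhuis tensor, and the scalar curvature stay bounded, and the Ricci curvature is $O((T-t)^{-1})$.}
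\end{abstract}

\section{Introduction}

Supersymmetric compactifications of the Type IIA string lead to a nonlinear equation for a $3$-form on a compact symplectic $6$-manifold $(M,\om)$ \cite{TY}. A non-degenerate $3$-form $\vp$ determines an almost-complex structure $J$ \cite{Hi}. The form is called primitive if $\om\wedge\vp=0$, and positive if $g=\om(\cdot,J\cdot)$ is then a metric. Fei, Phong, Picard, and Zhang \cite{FPPZ} introduced the (source-free) Type IIA flow of closed, primitive, positive forms,
\begin{equation}\label{flow}
\p_t\vp=d\Lambda d(|\vp|^2\hat\vp),\qquad \hat\vp=\star\vp ,
\end{equation}
where $\Lambda$ is the contraction with $\om$. They proved short-time existence and uniqueness. They also proved that a solution on a finite interval $[0,T)$ extends past $T$ if
\begin{equation}\label{old}
\sup_{M\times[0,T)}\left(\,\big|\log|\vp|^2\big|+|Rm|\,\right)<\infty .
\end{equation}
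The flow exists for all time and converges if $J$ is integrable \cite{FPPZ}, or if the initial data is close to a Calabi-Yau structure \cite{FPPZ2}. Klemyatin \cite{K} developed a compactness theory based on (\ref{old}). To our knowledge, (\ref{old}) has not been weakened, and the known finite-time singularities are all locally homogeneous \cite{FPPZ,Ra,Fei}.

\medskip
Other flows suggest what to expect. The Ricci flow continues under a bound on the Ricci curvature \cite{Se}, which need only be integrable in time \cite{He}. It also continues under a lower Ricci bound combined with an integral bound on the scalar curvature \cite{W}. A Ricci bound suffices for the $G_2$ Laplacian flow as well \cite{LW}. The scalar curvature is more delicate. A bound on it suffices for the K\"ahler-Ricci flow \cite{Z} and for the hypersymplectic flow \cite{FY}. For the Ricci flow, recent preprints show that it suffices in dimension $4$ but not in high dimensions \cite{O1,O2}. For the $G_2$ flow the question was raised in \cite{LW}; see \cite{HY} for recent progress. The natural question for the Type IIA flow is whether it continues as long as $|\vp|$, the Nijenhuis tensor, and the scalar curvature are bounded.

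We show that a lower Ricci bound alone suffices, and that the answer to this question is no, even on a Calabi-Yau manifold. There are three main difficulties.

\smallskip
$\bullet$ A lower Ricci bound gives no pointwise control of the Nijenhuis tensor or of $\na|\vp|$. We shall dominate both by the time derivative of $\log|\vp|^2$, and then prove that this function is uniformly continuous.

\smallskip
$\bullet$ The flow fixes $\om$ and the class $[\vp]$, so both forms must be exact on a bubble which shrinks to a point. We use a smoothing of the three-dimensional $A_2$ singularity whose periods are purely imaginary.

\smallskip
$\bullet$ Finitely many unstable modes must be removed by adjusting the initial data, without losing closedness or primitiveness. We use a Hamiltonian reparametrization, which turns the flow into a heat equation for closed $4$-forms.

\medskip
The idea of matching a shrinking stationary solution with a caloric polynomial on its asymptotic cone is due to Vel\'azquez \cite{V}. Stolarski \cite{St} showed that it yields singular mean curvature flows with bounded mean curvature; see also \cite{SS} for the Lagrangian case. Unlike those solutions, ours have no symmetry. The derivation of weighted estimates from Liouville theorems is a standard device in gluing problems, used for the Ricci flow in \cite{BK}.

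\section{Main results}

We write $f=|\vp|^2=e^u$. The Nijenhuis tensor of $J$ is denoted by $N$, the scalar curvature of $g$ by $R$, and the $J$-invariant part of the Ricci tensor by $\Ric^J$.

\subsection{A one-sided continuation criterion}

\begin{theorem}\label{th:ext}
Let $\vp(t)$ solve the Type IIA flow on a compact manifold for $t\in[0,T)$, with $T<\infty$. Assume that
\[
|\vp|^2\,\Ric\geq-K(t)\,g\qquad\text{with}\quad K\geq0,\quad\int_0^TK(t)\,dt<\infty .
\]
Then the flow extends smoothly past $T$.
\end{theorem}

Condition (\ref{old}) implies this hypothesis with $K$ constant. The shrinking sphere shows that no such theorem holds for the Ricci flow.

\subsection{Singularities with bounded Nijenhuis tensor and scalar curvature}

\begin{theorem}\label{th:sing}
There is a smooth quintic threefold $M\subset{\bf P}^4$, with a K\"ahler form $\om$ and a holomorphic volume form $\Omega$, which has the following property. For each integer $k\geq14$, there is a solution of the Type IIA flow on $(M,\om)$, defined on a finite interval $[0,T)$ and with $[\vp(t)]=[\re\Omega]$, such that

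{\rm (a)} $|u|+|\na u|+|\na^2u|+|N|+|R|+|\Ric^J|\leq C$;

{\rm (b)} $|\Ric|+|\na N|\leq C(T-t)^{-1}$;

{\rm (c)} $C^{-1}(T-t)^{-5k/6}\leq\max_M|Rm|\leq C(T-t)^{-5k/6}$.

\noindent
With suitable base points, the metrics $(T-t)^{-5k/6}g(t)$ converge smoothly to a complete Ricci-flat K\"ahler metric on a smoothing of $\{z_1^2+z_2^2+z_3^2=w^3\}\subset{\bf C}^4$.
\end{theorem}

Thus $\Ric$ cannot be replaced in Theorem \ref{th:ext} by $R$ or by $\Ric^J$, nor can $K$ be allowed to be $C/(T-t)$. This remains so if $u$ and $N$ are assumed to be bounded. Moreover, the long-time existence results of \cite{FPPZ,FPPZ2} do not extend to the whole cohomology class of a Calabi-Yau structure. These solutions realize the singularities called Type IVb in \cite{K}. We do not know whether bounds on $u$, $N$, and $\na N$ would suffice for continuation.

\section{The lower Ricci bound: proof of Theorem \ref{th:ext}}

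We use the following formulas from \cite[\S6.5, \S7.3]{FPPZ}, where $*$ denotes a bilinear pairing:
\begin{gather}
R=\Delta u-|N|^2,\qquad \Ric^J=(\na^2u)^J+N*N,\qquad \Ric-\Ric^J=\na N*g+N*N,\label{curv}\\
\p_tu=f(\Delta u+2|\na u|^2+|N|^2),\label{evolu}\\
\p_tg=f(-2\Ric+2\na^2u+\na u*\na u+\na u*N+N*N).\label{evolg}
\end{gather}
Replacing $K$ by the smallest admissible function, we may assume that it is continuous. Set $\kappa(t)=\int_0^tK$.

\subsection{Equivalence of the metrics}

Pull back the solution by the flow of $-\na f$, and keep the same notation. This removes the Hessian from (\ref{evolg}), so that
\begin{equation}\label{moving}
|\p_tg|\leq Cf(|\Ric|+|\na u|^2+|N|^2),\qquad
\p_tu=\Delta f+f|N|^2=f(R+|\na u|^2+2|N|^2).
\end{equation}
Since $f|N|^2=f\Delta u-fR\leq\Delta f+6K$, we have
\begin{equation}\label{twosided}
\Delta f\leq\p_tu\leq2\Delta f+6K .
\end{equation}
By the maximum principle, $u$ is bounded above and below. The hypothesis also gives $f|\Ric|\leq fR+9K$. Hence
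\begin{equation}\label{dominate}
\p_t(u+9\kappa)\geq f(|\Ric|+|\na u|^2+|N|^2)\geq C^{-1}|\p_tg| .
\end{equation}
Integrating in time at each point, we see that the metrics $g(t)$ are uniformly equivalent.

\subsection{Continuity of $u$}

In a fixed chart, the operator $\mathcal L=\p_i(\sqrt g\,g^{ij}\p_j)$ is now uniformly elliptic. By (\ref{dominate}), the function $\tilde f=f+C\kappa$ is nondecreasing in $t$ if $C$ is large. Because $\p_t\tilde f\geq0$, (\ref{twosided}) yields positive constants $c_1,c_2,C'$ with
\[
c_1\,\p_t(\tilde f-C'\kappa)\leq\mathcal L\tilde f\leq c_2\,\p_t\tilde f .
\]
Let $m_-$ and $m_+$ be the infimum and supremum of $\tilde f$ on $B_{4s}\times[t-4s^2,t]$. On this cylinder, the functions
\[
\tilde f-m_-\qquad\text{and}\qquad m_+-\tilde f+C'\big(\kappa-\kappa(t-4s^2)\big)
\]
are nonnegative supersolutions of $c_2\p_t-\mathcal L$ and $c_1\p_t-\mathcal L$ respectively. The weak Harnack inequality \cite{Tr} bounds the average of each over $B_s\times[t-3s^2,t-2s^2]$ by a constant times its infimum over $B_s\times[t-s^2,t]$. The sum of the two functions is at least $m_+-m_-$. Therefore, for some $c>0$,
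\[
\mathop{\rm osc}_{B_s\times[t-s^2,t]}\tilde f\leq(1-c)(m_+-m_-)+C'\int_{t-4s^2}^tK .
\]
By iteration, $\tilde f$ and $u$ are uniformly continuous on $M\times[T/2,T)$. So $u(t)$ converges uniformly as $t\to T$, and (\ref{dominate}) gives
\begin{equation}\label{tail}
\lim_{t\to T}\ \sup_{x\in M}\int_t^T(|\Ric|+|\na u|^2+|N|^2)(x,t')\,dt'=0 .
\end{equation}
In particular $g(t)$ converges uniformly to a continuous Riemannian metric.

\subsection{The curvature bound}

We conclude by a blow-up argument as in \cite{Se,LW}. Suppose that
\[
Q=|Rm|+|\na N|+|\na^2u|+|N|^2+|\na u|^2
\]
is unbounded. Choose $(x_i,t_i)$ with $Q_i=Q(x_i,t_i)=\max_{M\times[0,t_i]}Q\to\infty$. Multiply $\om$, $\vp$, and $t-t_i$ by $Q_i$, $Q_i^{3/2}$, and $Q_i$ respectively. This preserves the flow and the function $u$, and gives $Q\leq1$ on $[-1,0]$.

Put $X_j=|\na^ju|^2+|\na^{j-1}N|^2+|\na^{j-2}Rm|^2$. By \cite[\S8.5.4]{FPPZ}, if $j\geq3$ and $u,Q,X_2,\dots,X_{j-1}$ are bounded, then along (\ref{flow})
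\[
(\p_t-f\Delta)X_j\leq C(X_j+1),\qquad(\p_t-f\Delta)X_{j-1}\leq-fX_j+C .
\]
Apply the maximum principle to $(t-t')X_j+AX_{j-1}$, with $A$ large and $t'$ increasing with $j$. By induction, every $X_j$ is bounded on $[-1/2,0]$, uniformly in $i$. The rescaled integrand in (\ref{tail}) is therefore uniformly Lipschitz in time. The integral is scale invariant, so the integrand tends to $0$ uniformly at time $0$.

Since $g(t)$ converges uniformly to a continuous metric, the volume of a ball of any fixed radius in the rescaled metrics tends to its Euclidean value. A subsequence of the time $0$ slices, based at $x_i$, thus converges smoothly to a complete manifold on which $\Ric$, $N$, and $\na u$ vanish and balls have Euclidean volume. By the Bishop-Gromov theorem the limit is flat. This contradicts $Q=1$ at the base point. Hence (\ref{old}) holds, and the flow extends by \cite[Theorem 7]{FPPZ}. Q.E.D.

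\section{A Hamiltonian reparametrization}\label{s:gauge}

We begin now the proof of Theorem \ref{th:sing}. Let $L:\Lambda^2\to\Lambda^4$ be the isomorphism given by wedging with $\om$. If $\gamma$ is a primitive $3$-form, then $\Lambda d\gamma=L^{-1}d\gamma$. If $\Theta$ is a closed $4$-form, then $dL^{-1}\Theta$ is closed and primitive. We denote the Hodge Laplacian by $\Box=dd^\dagger+d^\dagger d$.

The form $F(\vp)=f\hat\vp$ is a cubic polynomial in $\vp$. Let $D$ be the derivative of the map $\vp\mapsto\hat\vp$. For primitive $\beta$ we have $\star\beta=J\beta$, and by \cite[\S4.2]{FPPZ}
\begin{equation}\label{var}
D\beta=-\star\beta+\frac2f\big((\beta,\vp)\hat\vp-(\beta,\hat\vp)\vp\big),\qquad
F'(\vp)\beta=fD\beta+2(\beta,\vp)\hat\vp .
\end{equation}

Let $\bar\vp(t)$ be a family of closed, primitive, positive forms with $\p_t\bar\vp=d\dot b$ for a given $2$-form $\dot b$. Set $\bar f=|\bar\vp|^2$, and take inner products and adjoints with respect to the metric $\bar g$ of $\bar\vp$. For a closed $4$-form $\Theta$, put
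\[
b=L^{-1}\Theta,\qquad\beta=db,\qquad\vp=\bar\vp+\beta,\qquad H=(\beta,\star\bar\vp),\qquad G(\beta)=F(\vp)-2H\vp .
\]
We consider the equation
\begin{equation}\label{main}
(\p_t+P)\Theta=\cE+\cQ(\Theta),\qquad P=d\bar fd^\dagger+d^\dagger\bar fd,
\end{equation}
whose right-hand side consists of the closed forms
\[
\cE=dF(\bar\vp)-\om\wedge\dot b,\qquad
\cQ(\Theta)=d\big(G(\beta)-G(0)\big)-\om\wedge d(\bar fd^\dagger b)+d(\bar fd^\dagger\Theta).
\]

\begin{lemma}\label{lm:gauge}
{\rm (a)} If $\Theta$ is a smooth closed solution of (\ref{main}) and $\vp$ is positive, then
\begin{equation}\label{modified}
\p_t\vp=d\Lambda dF(\vp)+\mathcal L_{X_H}\vp
\end{equation}
for a Hamiltonian vector field $X_H=\pm2J\na H$. A Hamiltonian isotopy thus carries $\vp$ to a solution of (\ref{flow}).

{\rm (b)} On closed $4$-forms, the linear part of $\cQ$ vanishes wherever $\bar\vp$ is parallel. In general it agrees on closed forms with an operator of first order.
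\end{lemma}

\pf Equation (\ref{main}) says that $\p_tb=\Lambda dG(\beta)-\dot b-d(\bar fd^\dagger b)$. Applying $d$ gives (a), since for primitive $\vp$ the form $\Lambda(dH\wedge\vp)$ is, up to sign, the contraction of $\vp$ with the Hamiltonian field of $H$.

Assume next that $\bar\vp$ is parallel. We claim that, for closed primitive $\beta$,
\begin{equation}\label{symb}
d\,G'(0)\beta=-\bar f\,\om\wedge d^\dagger\beta .
\end{equation}
Both sides are algebraic in $\na\beta$, so we may work on flat ${\bf R}^6$. There $\beta=dL^{-1}d\eta$ for some $\eta$, so it suffices to compare the symbols at a covector $\xi$ on primitive forms with $\xi\wedge\beta=0$. Choose a frame with $\xi=e^1$, $\om=e^{12}+e^{34}+e^{56}$, and
\[
\bar\vp=\tfrac12\bar f^{1/2}(e^1\wedge\gamma_1-e^2\wedge\gamma_2),\qquad
\star\bar\vp=\tfrac12\bar f^{1/2}(e^1\wedge\gamma_2+e^2\wedge\gamma_1),
\]
where $\gamma_1=e^{35}-e^{46}$ and $\gamma_2=e^{36}+e^{45}$. Then $\beta=e^1\wedge\gamma$, with $\gamma$ a primitive $2$-form in $e^3,\dots,e^6$. By (\ref{var}),
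\[
e^1\wedge G'(0)\beta=\bar f\,e^{12}\wedge\big(J\gamma+(\gamma,\gamma_1)\gamma_1+(\gamma,\gamma_2)\gamma_2\big)=\bar f\,e^{12}\wedge\gamma=\bar f\,\om\wedge\iota_\xi\beta .
\]
This proves (\ref{symb}). The linear part of $\cQ$ is therefore $\bar f(\Box\Theta-\om\wedge\Box b)$, which vanishes by the K\"ahler identities.

For general $\bar\vp$, the second-order terms at a point depend only on the value of $(\om,\bar\vp)$ there. By the flat case they vanish on the jets of closed forms. Hence they factor through $\na d\Theta$, up to terms of lower order. Q.E.D.

\section{The singularity model}

\subsection{The cone}

Let $\cC=\{z_1^2+z_2^2+z_3^2=w^3\}\setminus\{0\}$. By Li and Sun \cite{LS} (see also \cite[Theorem 1.2]{CS}), $\cC$ carries a Ricci-flat K\"ahler cone metric whose dilations are
\[
\Phi_s(z,w)=(s^{9/5}z,\,s^{6/5}w).
\]
Let $r$ be the radius function and $E=r\p_r$. The link $S=\{r=1\}$ is diffeomorphic to $S^5$. We normalize $d^c$ so that the K\"ahler form is $\om_\cC=dd^cr^2$. Let $\vp_\cC=\re\Omega_\cC$, where $\Omega_\cC$ is the positive multiple of $z_3^{-1}dz_1\wedge dz_2\wedge dw$ for which $|\vp_\cC|=1$.

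A tensor is homogeneous of rate $\mu$ if it has the form $r^\mu e$ with $\na_Ee=0$. A bound $O(r^\mu)$ includes the bound $O(r^{\mu-j})$ on the $j$-th derivative for every $j$. We have
\[
\na^\dagger\na(r^\mu e)=r^{\mu-2}\big(\na_S^\dagger\na_S-\mu(\mu+4)\big)e .
\]
Consequently,
\begin{equation}\label{gap}
\text{$\na^\dagger\na$ is a bijection from rate $\mu$ to rate $\mu-2$ whenever $-4<\mu<0$.}
\end{equation}

\subsection{A smoothing with imaginary periods}

For $0<\theta<\pi/2$, let $p_\theta(w)=w(w-e^{i\theta})(w-e^{-i\theta})$ and $Y_\theta=\{z_1^2+z_2^2+z_3^2=p_\theta(w)\}$. We equip $Y_\theta$ with the volume form $\Omega_Y$ given by the same formula as $\Omega_\cC$. This manifold is the Milnor fiber of the $A_2$ singularity. It has the homotopy type of the wedge of the two $3$-spheres
\[
\{(\sqrt{p_\theta(w)}\,x,\,w):\ x\in S^2,\ w\in[0,e^{\pm i\theta}]\}.
\]
In particular $H^2(Y_\theta)=0$. The periods of $\Omega_Y$ on these spheres are nonzero real multiples of $\int\sqrt{p_\theta}\,dw$ over the two segments. These integrals are, up to sign, $Z(\theta)$ and $\overline{Z(\theta)}$, where
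\[
Z(\theta)=e^{3i\theta/2}\int_0^1\sqrt{s(1-s)(1-se^{2i\theta})}\,ds .
\]
The last integral has positive real part, so $Z\neq0$. Also $\re Z(0)>0>\re Z(\pi/2)$. Fix $\theta_0\in(0,\pi/2)$ with $\re Z(\theta_0)=0$, and set $Y=Y_{\theta_0}$. (This is the classical Boutroux condition on the curve $y^2=p_\theta(w)$.) Then $\vp_Y=\re\Omega_Y$ is exact.

\begin{proposition}\label{pr:model}
After a constant rescaling of $\Omega_Y$, the manifold $Y$ carries a complete K\"ahler form $\om=dd^c\phi_Y$ with $|\vp_Y|=1$. Its end is symplectomorphic to $\{r\geq1\}\subset\cC$, and $\vp_Y=dB$ for a $2$-form $B$ which satisfies on the end
\begin{equation}\label{B}
B=\tfrac13\iota_E\vp_\cC+b_0+b_1,\qquad b_1=L^{-1}d\eta=O(r^{-13/5}),\qquad\eta=O(r^{-8/5}).
\end{equation}
Here $b_0$ is homogeneous of rate $-7/5$. For every function $h(r)$, the form $\beta=d(hb_0)$ on the cone is primitive and
\begin{equation}\label{mode}
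dD\beta=dF'(\vp_\cC)\beta=-\Box(h\,\om\wedge b_0)=\Big(h''+\frac{11}{5r}h'\Big)\,\om\wedge b_0 .
\end{equation}
\end{proposition}

\pf Call a tensor on the end admissible if it differs from the corresponding parallel tensor of the cone by a homogeneous tensor of rate $-12/5$ plus $O(r^{-18/5})$. Quadratic terms have rate $-24/5$. So admissibility is preserved by smooth algebraic operations. It is also preserved by the time-one flow of a vector field $V+O(r^{-13/5})$, with $V$ homogeneous of rate $-7/5$.

\smallskip
$\bullet$ Step 1: the metric. After a translation, $p_{\theta_0}=w^3+a_1w+a_0$. The dilation $\Phi_{1/r}$ changes the coefficients to $(a_1r^{-12/5},a_0r^{-18/5})$. Identify the ends of $Y$ and $\cC$ by projecting along a dilation-invariant complement to $T\cC$. Taylor expansion in the two coefficients shows that $\Omega_Y$, and hence the complex structure of $Y$, is admissible.

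Let $\phi_1$ be homogeneous of rate $-2/5$. The form $\om'=dd^c(r^2+\phi_1)$, computed on $Y$, is admissible. By (\ref{gap}) we can choose $\phi_1$ so as to cancel the leading term of $v=\log|\vp_Y|^2_{\om'}$, and then $v=O(r^{-18/5})$. Taking a regularized maximum with $A+\log(1+|z|^2+|w|^2)$, for $A$ large, extends $r^2+\phi_1$ from infinity to a strictly plurisubharmonic function on $Y$.

By \cite[Theorem 2.1]{CH}, on an asymptotically conical K\"ahler threefold the equation $(\om'+dd^c\phi_2)^3=e^v\om'^3$, with $v=O(r^\mu)$ and $-6<\mu<-2$, has a solution $\phi_2=O(r^{\mu+2})$. We obtain an admissible K\"ahler form $\om=dd^c\phi_Y$ with $|\vp_Y|=1$.

\smallskip
$\bullet$ Step 2: the identification of the end. The difference $\om-\om_\cC$ has a primitive which is homogeneous of rate $-7/5$ up to $O(r^{-13/5})$. Moser's argument changes the identification so that $\om=\om_\cC$ for large $r$, while
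\[
\vp_Y=\vp_\cC+\vp_1+O(r^{-18/5})
\]
with $\vp_1$ homogeneous of rate $-12/5$. The form $\vp_1$ is closed and primitive. It is orthogonal to $\vp_\cC$ because $|\vp_Y|=1$. The flow of a homogeneous Hamiltonian $\psi$ of rate $-2/5$ changes $(\vp_1,\hat\vp_\cC)$ by a nonzero multiple of $\Delta\psi$. By (\ref{gap}) we can therefore arrange $(\vp_1,\hat\vp_\cC)=0$ as well. Then $d\hat\vp_Y=0$ and (\ref{var}) give $d^\dagger\vp_1=0$. After rescaling, the identification holds on $\{r\geq1\}$.

\smallskip
$\bullet$ Step 3: the leading term. Let $b_0=\frac53\iota_E\vp_1$. Then $db_0=\vp_1$ and $\iota_Eb_0=0$. Since $E$ is a gradient, $\iota_E$ anticommutes with $d^\dagger$, so $d^\dagger b_0=0$ and $\Box b_0=0$. On the trace and on the $(2,0)+(0,2)$-part of a $2$-form, $\Box$ equals $\na^\dagger\na$ because the cone is Ricci-flat K\"ahler. By (\ref{gap}), $b_0$ is therefore primitive and of type $(1,1)$.

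It follows that $\om\wedge hb_0=-\star(hb_0)$ is closed. So $\beta=h\vp_1+dh\wedge b_0$ is primitive, and it is of type $(2,1)+(1,2)$. Hence $D\beta=F'(\vp_\cC)\beta=-\star\beta$, and $-d\star\beta=\star\Box(hb_0)$. Finally,
\[
\Box(hb_0)=-(\Delta h)b_0-2h'\na_{\p_r}b_0=-\Big(h''+\frac5rh'-\frac{14}{5r}h'\Big)b_0 ,
\]
which proves (\ref{mode}).

\smallskip
$\bullet$ Step 4: the remainder. Integrating $\vp_Y-\vp_\cC-\vp_1$ radially from infinity gives a primitive $b_1=O(r^{-13/5})$. The form $\om\wedge b_1$ is closed and $H^4(S)=0$. Integrating it radially from $r=1$ gives $\eta$. Since $\vp_Y$ is exact and $H^2(S)=0$, the primitive (\ref{B}) extends to all of $Y$. Q.E.D.

\medskip
As $\om$ is exact and $H^1(S)=0$, the field $E$ extends to $Y$ with $\mathcal L_E\om=2\om$. Its flow extends the dilations $\Phi_s$ to $Y$. Flowing backward extends the identification of the end to a symplectic embedding $\cC\subset Y$. We set $r=0$ on the compact set $Y\setminus\cC$. For $\ell>0$, define
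\[
B_\ell=\ell^3\Phi_{1/\ell}^*B,\qquad\vp_\ell=dB_\ell,\qquad\eta_\ell=\ell^5\Phi_{1/\ell}^*\eta .
\]
Then $(\om,\vp_\ell)$ is a copy of the structure on $Y$, scaled by $\ell$. On $\{r\geq\ell\}$,
\begin{equation}\label{Bl}
B_\ell=\tfrac13\iota_E\vp_\cC+\ell^{12/5}b_0+L^{-1}d\eta_\ell,\qquad(\ell\p_\ell)^j\eta_\ell=O(\ell^{18/5}r^{-8/5})\quad(j\geq0).
\end{equation}

\subsection{The quintic}

Fix a cutoff function $\chi$, equal to $1$ near $[0,1]$ and to $0$ near $[2,\infty)$.

\begin{proposition}\label{pr:quintic}
There is a smooth quintic $M$, with a K\"ahler form $\om$ and a holomorphic volume form $\Omega$, into which $\{r\leq4\}\subset Y$ embeds symplectically so that:

{\rm (a)} $\re\Omega$ is exact on $\{r\leq4\}$;

{\rm (b)} there is a closed, primitive, positive form $\vp_*$ on $M\setminus\{r=0\}$, equal to $\vp_\cC$ on $\{0<r\leq1\}$ and to $\re\Omega$ outside $\{r\leq2\}$.
\end{proposition}

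\pf Fix a small $\ell_1>0$, and choose a ball ${\bf B}_a\subset{\bf C}^4$ containing $W=\{r\leq5/\ell_1\}\subset Y$. Consider the polynomials of degree at most $5$ close to the defining polynomial of $Y$. Each defines a quintic in ${\bf P}^4$ whose part in ${\bf B}_{3a}$ is a small graph over $Y$, with residue form close to $\Omega_Y$.

The ratio of the two periods of this form on $W$ is a holomorphic function of the coefficients. It is real at $Y$. It is not constant, as the family $Y_\theta$ shows. Hence its imaginary part takes both signs in every small ball around $Y$ in the space of coefficients. The smooth quintics form a dense connected subset of such a ball. So there are smooth quintics $M$, arbitrarily close to $Y$, for which the ratio is real. Multiplying the residue form by a phase close to $1$, we obtain $\Omega$ with $\re\Omega$ exact on $W$.

Transported to $M\cap{\bf B}_{2a}$, the function $\phi_Y$ remains strictly plurisubharmonic. Choose $A,A'$ so that $A\log(1+|z|^2+|w|^2)-A'$ is less than $\phi_Y-1$ on ${\bf B}_a$ and greater than $\phi_Y+1$ near $\p{\bf B}_{2a}$. The regularized maximum of the two functions defines a K\"ahler form on $M$, equal to a multiple of the Fubini-Study form outside ${\bf B}_{2a}$. On $W$ it differs from the K\"ahler form of $Y$ by the differential of a small $1$-form. Moser's argument gives a symplectic embedding of $\{r\leq4/\ell_1\}$ close to the inclusion.

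Now rescale by $\ell_1$. Then (a) holds, and $\re\Omega$ is as close as we like to $\vp_{\ell_1}$ in $C^\infty$. If $\ell_1$ is small, it is thus close to $\vp_\cC$ on $\{1\leq r\leq2\}$. Since $H^3(S)=H^4(S)=0$, we can write $\re\Omega-\vp_\cC=dL^{-1}d\eta'$ on this annulus with $\eta'$ small. Take $\vp_*=\vp_\cC+dL^{-1}d\big((1-\chi(r))\eta'\big)$ there. Q.E.D.

\medskip
We extend $r$ to $M$ by setting $r=4$ outside $\{r\leq4\}$.

\section{The approximate solution}

Fix an integer $k\geq14$. We place the singular time at $t=0$ and write $\tau=-t$. Let
\[
\ell=\tau^{5k/12},\qquad h(r,t)=\sum_{j=0}^kc_j\tau^{k-j}r^{2j},\qquad c_0=1,\quad c_{j+1}=-\frac{(k-j)\,c_j}{(2j+2)(2j+16/5)} .
\]
Then $\p_th=h''+\frac{11}{5r}h'$ and $h(0,t)=\tau^k=\ell^{12/5}$. Put $\chi_\ell=1-\chi(r/\ell)$. For a small $r_0<1/2$ and $\tau\leq r_0^2$, define
\begin{equation}\label{barb}
\bar b=\begin{cases}B_\ell+\chi_\ell\,(h-\tau^k)\,b_0,& r\leq r_0,\\[2pt]
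\frac13\iota_E\vp_\cC+\chi(r/r_0)\,h\,b_0+L^{-1}d\big(\chi(r/r_0)\eta_\ell\big),& r_0\leq r\leq2r_0 .\end{cases}
\end{equation}
The two expressions match by (\ref{Bl}). Let $\bar\vp=d\bar b$ on $\{r\leq2r_0\}$ and $\bar\vp=\vp_*$ elsewhere. This is a closed form on $M$, and it is primitive by Proposition \ref{pr:model}. We have $\p_t\bar\vp=d\dot b$, where $\dot b=\p_t\bar b$ is extended by zero.

The forms $\bar\vp$ and $\re\Omega$ agree outside $\{r\leq2\}$, and both are exact on $\{r\leq4\}$. Since $H^2(S)=0$, it follows that $[\bar\vp]=[\re\Omega]$.

\subsection{Weighted norms}

We use the weights
\[
\rho=\max(r,\ell),\qquad\lambda=(\tau+\rho^2)^{1/2},\qquad\delta=\lambda^{2k}\rho^{-12/5}.
\]
The function $\delta$ is bounded. It is comparable to $(\ell/\rho)^{12/5}$ where $\rho^2\leq\tau$, and to $\rho^{2k-12/5}$ where $\rho^2\geq\tau$.

To a point $(x,t)$ we attach the backward parabolic cylinder of radius a small fixed multiple of $\rho(x,t)$, intersected with the time interval under consideration. On it the three weights vary by bounded factors. Fix $\alpha\in(0,1)$. Let $|\Psi|_{j;x,t}$ be the parabolic $C^{j+\alpha}$ norm of $\Psi$ on this cylinder, made scale invariant by measuring lengths in units of $\rho$. Set
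\[
\|\Psi\|_{j,m,q}=\sup_{x,t}\ \rho^m\lambda^{-q}\,|\Psi|_{j;x,t}.
\]
From now on, $\Psi=O(v)$ means that $|\rho^j\na^j\Psi|_{0;x,t}\leq C_jv(x,t)$ for all $j$.

\begin{lemma}\label{lm:error}
If $r_0$ is small, then $\bar\vp$ is positive, and
\begin{gather}
\vp_\ell-\vp_\cC=O(\delta)\quad\text{on }\{\ell\leq r\leq r_0\},\label{e1}\\
\bar\vp-\vp_\ell=O(\delta\rho^2\lambda^{-2})=O(\lambda^{5k/3-2})\quad\text{on }\{r\leq r_0\},\label{e2}\\
\cE=O(\delta^{3/2}\rho\lambda^{-2})=O(\rho^{-4}\lambda^{3k-3/5})\quad\text{on }M.\label{e3}
\end{gather}
\end{lemma}

\pf Estimate (\ref{e1}) follows from (\ref{Bl}). Estimate (\ref{e2}) follows from $h-\tau^k=O(\rho^2\lambda^{2k-2})$ and the identity $\delta\rho^2\lambda^{-2}=\delta^{1/6}\lambda^{5k/3-2}$. In both, the constants are independent of $r_0$. On $\{r_0\leq r\leq2r_0\}$ we have $|\bar\vp-\vp_\cC|\leq Cr_0^{2k-12/5}$. So $\bar\vp$ is positive for small $r_0$, which we now fix.

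For (\ref{e3}), recall that $dF(\vp_\ell)=0$. On $\{r\leq2\ell\}$, each of $dF(\bar\vp)$ and $\dot b$ is $O(\ell/\tau)$, as required. On $\{r\geq r_0\}$ we have $\cE=O(1)$. In between, $\bar\vp-\vp_\ell=d((h-\tau^k)b_0)$. By (\ref{e1}), (\ref{e2}), and (\ref{mode}),
\[
dF(\bar\vp)=dF'(\vp_\cC)(\bar\vp-\vp_\ell)+O(\delta^2\rho\lambda^{-2})=\p_th\;\om\wedge b_0+O(\delta^2\rho\lambda^{-2}).
\]
On the other hand $\om\wedge\dot b=\p_th\;\om\wedge b_0+d\p_t\eta_\ell$, and by (\ref{Bl})
\[
d\p_t\eta_\ell=O(\lambda^{3k-2}\rho^{-13/5})=O(\delta^{3/2}\rho\lambda^{-2}).
\]
The leading terms cancel. Q.E.D.

\medskip
In particular the metrics $\bar g(t)$ have uniformly bounded geometry on the rescaled cylinders, so the Schauder estimates for $\p_t+P$ hold there with uniform constants.

\section{Estimates for the linear equation}

\subsection{Liouville theorems}

For $4$-forms on the cone, we have
\[
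\Box=-\na_{\p_r}^2-\frac5r\na_{\p_r}+\frac{A}{r^2},
\]
where $A$ is a self-adjoint elliptic operator on $S$. Let $e_j$ be an orthonormal basis of eigensections of $A$, extended by radial parallel transport.

\begin{lemma}\label{lm:hardy}
The eigenvalues of $A$ have the form $\nu_j^2-4$ with $\nu_j>0$.
\end{lemma}

\pf Let $Ae_j=ae_j$, and let $\Psi=r^{-2}\zeta(\log r)e_j$ with $\zeta$ compactly supported. Then
\[
\|d\Psi\|^2_{L^2}+\|d^\dagger\Psi\|^2_{L^2}=\int_{\bf R}\big(\zeta'^2+(a+4)\zeta^2\big).
\]
Let $\zeta\to1$ with $\int\zeta'^2\to0$. We find that $a\geq-4$, and that $r^{-2}e_j$ is closed and coclosed if $a=-4$. In that case its Hodge dual is $\gamma_2+r^{-1}dr\wedge\gamma_1$, with $\gamma_1,\gamma_2$ forms on $S$ satisfying $d\gamma_1=d\gamma_2=0$ and $d^\dagger\gamma_2=\pm2\gamma_1$. So $\gamma_1=0$ and $\gamma_2$ is harmonic. Since $H^2(S)=0$, we get $e_j=0$, a contradiction. Q.E.D.

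\medskip
In the next two lemmas, $\Psi$ is either a $4$-form and $m=2$, or a function and $m=1/5$.

\begin{lemma}\label{lm:liouville}
Let $(\p_t+\Box)\Psi=0$ for $t\leq0$, either on $\cC$ with $|\Psi|\leq Cr^{-m}$, or on $Y$ with $|\Psi|\leq C(1+r)^{-m}$. Then $\Psi=0$.
\end{lemma}

\pf On $\cC$, expand $\Psi$ in eigensections on the link. Write a coefficient as $r^{-m}\zeta$ and put $x=\log r$. Then $\zeta$ is bounded and
\[
e^{2x}\p_t\zeta=\p_x^2\zeta+(4-2m)\p_x\zeta-c\,\zeta,\qquad c>0 .
\]
Here $c=\nu_j^2$ for $4$-forms, and $c\geq m(4-m)$ for functions. The equation is invariant under time translations and parabolic dilations. Using these and interior estimates, we may pass to a limit in which $\sup|\zeta|$ is attained. The maximum principle then forces it to be $0$.

On $Y$, a bounded ancient caloric function is constant because $\Ric=0$. This settles the case of functions. For a $4$-form, interior estimates show that $\Xi=\p_t\Psi$ is $O(r^{-4})$ together with its derivatives, so it is bounded in $L^2$. Its energy $\|d\Xi\|^2+\|d^\dagger\Xi\|^2=-\frac12\p_t\|\Xi\|^2$ is nonincreasing and integrable on $(-\infty,0]$, hence zero. Thus $\Xi$ is independent of $t$. As $\Psi$ is bounded, $\Xi=0$ and $\Box\Psi=0$.

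Integrating by parts against logarithmic cutoffs, we find that $\Psi=O(r^{-2})$ is closed and coclosed. Since $H^2(Y)=H^1(S)=0$, radial integration gives $\star\Psi=d\gamma$ with $\gamma=O(r^{-1}\log r)$. The scalar Laplacian on $Y$ maps the functions which are $O(r^{1/2})$ onto those which are $O(r^{-3/2})$ \cite[\S2.2]{CH}. So we can add an exact form to $\gamma$ and arrange $d^\dagger\gamma=0$ and $\gamma=O(r^{-1/2})$. Then $\Box\gamma=0$. By Bochner's formula and the maximum principle, $\gamma=0$. Q.E.D.

\subsection{The inner estimate}

We work on $M\times[-\tau_0,-\tau_1]$ with $0\leq\tau_1<\tau_0$, omitting the right endpoint if $\tau_1=0$. Constants in this section do not depend on $\tau_0$ or $\tau_1$.

\begin{lemma}\label{lm:inner}
For each $q>0$ there are $c,C>0$ such that, if $\tau_0$ is small enough and $\|\Psi\|_{2,m,q}<\infty$, then
\[
\|\Psi\|_{2,m,q}\leq C\Big(\|(\p_t+P)\Psi\|_{0,m+2,q}+\|\Psi(-\tau_0)\|+\sup_{\rho^2\geq c\tau}\rho^m\lambda^{-q}|\Psi|\Big).
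\]
Here $\|\Psi(-\tau_0)\|$ is the spatial $C^{2+\alpha}$ norm with the same weight as $\|\cdot\|_{2,m,q}$.
\end{lemma}

\pf Otherwise there is a sequence with $c_i\to0$, $\tau_{0,i}\to0$, and $\|\Psi_i\|_{2,m,q}=1$, for which the three terms on the right tend to $0$. By the Schauder estimates, $\rho^m\lambda^{-q}|\Psi_i|$ is bounded away from $0$ at some points $(x_i,t_i)$. At these points $\rho_i^2<c_i|t_i|$, where $\rho_i=\rho(x_i,t_i)$.

Rescale parabolically by $\rho_i$ around time $t_i$, and multiply $\Psi_i$ by the value of $\rho^m\lambda^{-q}$ at $(x_i,t_i)$. On compact sets, the ratios $\ell/\ell(t_i)$ and $\lambda/\lambda(x_i,t_i)$ tend to $1$. By Lemma \ref{lm:error}, a subsequence of the backgrounds converges to a static limit. It is a multiple of $Y$ if $\rho_i/\ell(t_i)$ is bounded, and it is $\cC$ otherwise.

The forms converge to a nonzero solution of the heat equation with the bound in Lemma \ref{lm:liouville}. If the rescaled initial times stay bounded, this solution vanishes initially, and we extend it to the past by zero. In either case we contradict Lemma \ref{lm:liouville}. Q.E.D.

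\subsection{The unstable modes}

Fix $q$ outside the discrete set $\{\nu_j+2n:\ n=0,1,2,\dots\}$, with
\begin{equation}\label{q}
5k/2<q<3k-3/5 .
\end{equation}
Let $\mathcal H$ be the space of $4$-forms on $\cC$ which are square integrable against $e^{-r^2/4}$. With $L_n^{(\nu)}$ the Laguerre polynomials, the forms
\[
\Psi_{jn}=r^{\nu_j-2}L_n^{(\nu_j)}(r^2/4)\,e_j
\]
are an orthogonal basis of $\mathcal H$. Let $\Pi$ be the orthogonal projection on the finitely many $\Psi_{jn}$ with $\nu_j+2n<q$.

For a time-dependent $4$-form, write $\Theta^{\tau}=\tau^{-2}\Phi^*_{\sqrt\tau}\Theta(-\tau)$. Suppose that $\Theta$ solves the heat equation on $\cC$, and that
\begin{equation}\label{growth}
|\Theta|+r|\na\Theta|+r^2|\na^2\Theta|\leq Cr^{-2}(r^2+\tau)^{q/2}.
\end{equation}
Then there are constants $c_{jn}$ such that
\begin{equation}\label{coeff}
\langle\Theta^\tau,\Psi_{jn}\rangle_{\mathcal H}=c_{jn}\,\tau^{(\nu_j+2n-2)/2},\qquad\|\Theta^\tau\|_{\mathcal H}\leq C\tau^{(q-2)/2}.
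\end{equation}
The first identity follows from Laguerre's equation by integration by parts. The boundary terms at the vertex are $O(r^{\nu_j})$, and they vanish in the limit by Lemma \ref{lm:hardy}.

Let $U$ be the image under $\Pi$ of the space of forms $d\gamma$, with $\gamma$ smooth and compactly supported in $\cC$. Choose a space $\mathcal Z$ of such forms which $\Pi$ maps isomorphically onto $U$. We note that
\begin{equation}\label{dense}
\Pi\Theta^\tau\in U\quad\text{if $\Theta$ is closed and satisfies (\ref{growth}).}
\end{equation}
Indeed $\Theta^\tau=d\gamma$, where $\gamma=\int_0^1\Phi_s^*\iota_E\Theta^\tau\,\frac{ds}s$ satisfies $|\gamma|\leq Cr^{-1}(1+r)^q$. Cutting off $\gamma$ near $0$ and $\infty$ and mollifying approximates $\Theta^\tau$ in $\mathcal H$.

Let $\mathcal X$ be the Banach space of closed $4$-forms $\Theta$ on $M$, depending on time, with $\|\Theta\|_{2,2,q}<\infty$ and $\Theta^{\tau_0}\in\mathcal Z$. The last condition means that the initial value is a dilate of an element of $\mathcal Z$, extended by zero. It is thus smooth, and supported where $r$ is comparable to $\sqrt{\tau_0}$.

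\begin{proposition}\label{pr:linear}
Let $\tau_0$ be small and $\tau_1=0$. For every weakly closed $4$-form $\mathcal F$ with $\|\mathcal F\|_{0,4,q}<\infty$, there is a unique $\Theta\in\mathcal X$ with $(\p_t+P)\Theta=\mathcal F$. It satisfies
\begin{equation}\label{apriori}
\|\Theta\|_{2,2,q}\leq C_0\|\mathcal F\|_{0,4,q}.
\end{equation}
\end{proposition}

\pf For $\tau_1>0$, define $\pi(\Theta)\in U$ as follows: set $\Theta$ equal to zero outside $\{\ell\leq r\leq r_0\}$, and project $\Theta^{\tau_1}$ orthogonally on $U$. We first prove (\ref{apriori}) for all $\tau_1\geq0$ and all $\Theta\in\mathcal X$, assuming $\pi(\Theta)=0$ if $\tau_1>0$.

If it fails, there is a sequence with $\tau_{0,i}\to0$, $\|\Theta_i\|_{2,2,q}=1$, and $\|\mathcal F_i\|_{0,4,q}\to0$. Since $\mathcal Z$ is finite dimensional, the initial term in Lemma \ref{lm:inner} is controlled by the last term, once $c$ is decreased. So $\rho^2\lambda^{-q}|\Theta_i|$ is bounded away from $0$ at points $(x_i,t_i)$ with $\rho_i^2\geq c|t_i|$.

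The ratio $\rho_i^2/\tau_{0,i}$ is bounded. Otherwise $\Theta_i(x_i,-\tau_{0,i})=0$ along a subsequence, and integrating the bound on $\p_t\Theta_i$ would give $\rho^2\lambda^{-q}|\Theta_i|\leq C\tau_{0,i}/\rho_i^2\to0$ at $(x_i,t_i)$.

Rescale parabolically by $\rho_i$, keeping the time $0$ fixed, and multiply $\Theta_i$ by $\rho_i^{2-q}$. The backgrounds converge to $\cC$. Passing to a subsequence, let $\tau_{0,i}/\rho_i^2\to T_0\in(0,\infty]$ and $\tau_{1,i}/\rho_i^2\to T_1<\infty$. The forms converge to a closed solution $\Theta$ of the heat equation for $T_1\leq\tau\leq T_0$. It satisfies (\ref{growth}), it is continuous up to the finite endpoints, and it is not identically zero.

We claim that $c_{jn}=0$ when $\nu_j+2n<q$. If $T_1=0$, this follows by letting $\tau\to0$ in (\ref{coeff}). If $T_1>0$, dominated convergence shows that $\Theta^{T_1}$ is orthogonal to $U$, and then $\Pi\Theta^{T_1}=0$ by (\ref{dense}).

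The remaining coefficients vanish too. If $T_0=\infty$, let $\tau\to\infty$ in (\ref{coeff}). If $T_0<\infty$, then $\Theta^{T_0}\in\mathcal Z$ and $\Pi\Theta^{T_0}=0$, so $\Theta^{T_0}=0$. Hence $\Theta=0$. This contradiction proves (\ref{apriori}), and with it uniqueness.

For existence, let $\tau_1>0$. The Cauchy problem can be solved for any $\Theta^{\tau_0}\in\mathcal Z$. The form $\Xi=d\Theta$ is a weak solution of $\p_t\Xi+dd^\dagger(\bar f\Xi)=0$ with zero initial value. The energy estimate for $\int\bar f|\Xi|^2$ shows that it vanishes, so $\Theta$ is closed. The map $\Theta^{\tau_0}\mapsto\pi(\Theta)$ from $\mathcal Z$ to $U$ is affine, and its linear part is injective by (\ref{apriori}). As $\dim\mathcal Z=\dim U$, some solution has $\pi(\Theta)=0$. Now let $\tau_1\to0$ along a subsequence, using (\ref{apriori}). Q.E.D.

\section{Formation of the singularity: proof of Theorem \ref{th:sing}}

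\subsection{Solving the nonlinear equation}

Let $\epsilon=q-5k/2$, so that $0<\epsilon<k/2<5k/3-2$. By (\ref{e3}) and (\ref{q}), there is a constant $A$, independent of $\tau_0$, with $2C_0\|\cE\|_{0,4,q}\leq A$. We claim that, for small $\tau_0$ and all $\Theta,\Theta'$ in the ball of radius $A$ in $\mathcal X$,
\begin{equation}\label{contr}
\|\cQ(\Theta)-\cQ(\Theta')\|_{0,4,q}\leq\frac1{2C_0}\|\Theta-\Theta'\|_{2,2,q}.
\end{equation}
Write $\cQ(\Theta)=\cQ_1\Theta+d\,G_2(\beta)$, where $\cQ_1$ is linear and $G_2$ consists of the quadratic and cubic terms of $G$. In the ball we have
\begin{equation}\label{beta}
|\beta|_{1;x,t}\leq CA\rho^{-3}\lambda^q=CA\,\delta^{5/4}\lambda^\epsilon .
\end{equation}
Let $r_1<r_0/2$ be small.

On the cylinders where $\lambda\leq r_1$, compare $\cQ_1$ with the same operator for $\vp_\ell$. The latter vanishes on closed forms by Lemma \ref{lm:gauge}(b). By (\ref{e2}), the scale-invariant coefficients of the difference are $O(\lambda^\epsilon)$. Together with (\ref{beta}), this bounds the Lipschitz constant of $\cQ$ on these cylinders by $Cr_1^\epsilon$, with $C$ depending on $A$ but not on $\tau_0$ or $r_1$. Fix $r_1$ so that this is at most $1/(2C_0)$.

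On the other cylinders $\rho\geq r_1/2$ when $\tau_0$ is small. They reach back to time $-\tau_0$, and elements of $\mathcal X$ vanish on them at that time. By interpolation, the $C^\alpha$ norms of $\Theta$ and $\na\Theta$ there are $o(1)\|\Theta\|_{2,2,q}$ as $\tau_0\to0$. By Lemma \ref{lm:gauge}(b), $\cQ_1$ is of first order. Each term of $dG_2(\beta)$ contains an undifferentiated factor of $\beta$ and at most one factor of $\na\beta$. So the Lipschitz constant on these cylinders is $o(1)$. This proves (\ref{contr}).

\medskip
Proposition \ref{pr:linear} and the contraction principle now give a solution $\Theta\in\mathcal X$ of (\ref{main}) on $[-\tau_0,0)$. The same estimates show that $\beta$ is uniformly small, so $\vp=\bar\vp+\beta$ is positive. On each rescaled cylinder, (\ref{main}) is a quasilinear system whose principal part is close to that of $\p_t+P$. Differentiating it and applying the Schauder estimates repeatedly, we find that $\Theta$ is smooth and
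\begin{equation}\label{final}
\beta=O(\delta^{5/4}\lambda^\epsilon),\qquad\vp-\vp_\ell=O(\lambda^\epsilon)\ \text{ on }\{r\leq r_0\},\qquad\vp-\vp_\cC=O(\delta)\ \text{ on }\{\ell\leq r\leq r_0\}.
\end{equation}
By Lemma \ref{lm:gauge}(a), a Hamiltonian isotopy carries $\vp$ to a solution of the Type IIA flow in the class $[\re\Omega]$, with $T=\tau_0$ after a shift of time. The assertions of Theorem \ref{th:sing} are invariant under diffeomorphisms, so we verify them for $\vp$.

By (\ref{final}), $|Rm|\leq C\rho^{-2}\leq C\ell^{-2}$, and $\ell^{-2}\Phi_\ell^*g(t)$ converges smoothly on compact sets to the metric of $Y$. The manifold $Y$ is simply connected with $H_3(Y)\neq0$, so it is not flat. Since $\ell^2=\tau^{5k/6}$, this proves (c) and the convergence statement.

\subsection{An improved estimate}

The bounds (\ref{final}) are too weak to give (a) and (b) directly. We improve them by applying Lemma \ref{lm:inner} to the equations for $d\hat\vp$ and $u$. Constants may now depend on the solution.

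\begin{lemma}\label{lm:improve}
Let $\Psi$ and $m$ be as in Lemma \ref{lm:inner}, with $\Psi$ smooth for $-\tau_0\leq t<0$, and let $q'>0$. Let $P'=P+\sum_{j\leq2}\rho^{j-2}A_j\na^j$ with $A_j=O(\lambda^\epsilon)$. Assume that $\|(\p_t+P')\Psi\|_{0,m+2,q'}<\infty$, and that $\Psi=O(\rho^{-m}\lambda^{q'})$ on $\{\rho^2\geq c\tau\}$ for every $c>0$. Then $\|\Psi\|_{2,m,q'}<\infty$.
\end{lemma}

\pf Apply Lemma \ref{lm:inner} on $[-\tau_0',-\tau_1]$ with $\tau_1>0$. For $r_2$ small, the contribution of $(P-P')\Psi$ from $\{\lambda\leq r_2\}$ is at most half of the left-hand side. If $\tau_0'\leq r_2^2/2$, then $\rho^2\geq\tau$ on $\{\lambda\geq r_2\}$, so the contribution from there is bounded by hypothesis. The resulting bound is independent of $\tau_1$. Q.E.D.

\subsection{The Nijenhuis tensor}

Let $\Sigma=d\hat\vp=\om\wedge\sigma$. Since $\vp$ is closed, $\Sigma$ has type $(2,2)$ \cite[\S9.1]{FPPZ}, and $\sigma$ is a primitive $(1,1)$-form. The $(2,2)$-part of $d(\vp+i\hat\vp)$ is the contraction of $N$ with $\vp+i\hat\vp$, and this contraction is injective. So $N$ is a linear function of $\Sigma$, with coefficients algebraic in $\vp$.

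In this paragraph $\star$ and $d^\dagger$ refer to the metric of $\vp$. Since $\Lambda(df\wedge\hat\vp)=\iota_{\na f}\vp$ \cite[\S7.1]{FPPZ}, equation (\ref{modified}) reads
\[
\p_t\vp=d(f\sigma)+\mathcal L_X\vp,\qquad X=\na f+X_H .
\]
The form $d\sigma$ is primitive. Differentiating $\sigma\wedge\vp=\sigma\wedge\hat\vp=0$ gives $(d\sigma,\hat\vp)=0$ and $(d\sigma,\vp)=|\sigma|^2$. Also $\star d\sigma=d^\dagger\Sigma$, because $\star\Sigma=-\sigma$. The map $\vp\mapsto\hat\vp$ commutes with diffeomorphisms, so (\ref{var}) yields
\[
\p_t\Sigma+d(fd^\dagger\Sigma)=d\big(\iota_X\Sigma+2|\sigma|^2\hat\vp+D(df\wedge\sigma)\big).
\]
Each term on the right contains a factor of $\Sigma$ or $\sigma$. We regard this as a linear equation $(\p_t+P')\Sigma=0$, adding the term $d^\dagger fd\Sigma=0$. By (\ref{e1}), (\ref{e2}), and (\ref{final}), the operator $P'$ is as in Lemma \ref{lm:improve}. On $\{\ell\leq r\leq r_0\}$, its scale-invariant coefficients differ from those of $\Box$ on the cone by $O(\delta)$.

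We compare $\Sigma$ with
\[
\bar\Sigma=\chi_\ell\,\chi(r/r_0)\,\p_th\;\om\wedge b_0=O(\delta\rho\lambda^{-2}).
\]
By (\ref{mode}), the form $\p_th\;\om\wedge b_0$ solves the heat equation on the cone. The cutoffs vary only where $\delta$ is bounded below. Hence
\[
(\p_t+P')(\Sigma-\bar\Sigma)=O(\delta^2\rho^{-1}\lambda^{-2})=O(\rho^{-4}\lambda^{5k/2-2}).
\]
On $\{\rho^2\geq c\tau\}$, the weights $\rho$ and $\lambda$ are comparable. There we expand $\hat\vp$ around $\vp_\ell$ and use $d\hat\vp_\ell=0$, (\ref{mode}), and (\ref{final}). This gives
\[
\Sigma-\bar\Sigma=O(\delta^2\rho^{-1})+O(\delta^{5/4}\rho^{-1})=O(\rho^{-2}\lambda^{5k/2-2}).
\]
Lemma \ref{lm:improve}, with $q'=5k/2-2$, now shows that
\[
|\Sigma-\bar\Sigma|_{2;x,t}\leq C\rho^{-2}\lambda^{5k/2-2}=C\delta^{5/4}\rho\lambda^{-2}
\]
everywhere. Therefore
\begin{equation}\label{N}
|N|_{1;x,t}\leq C\delta\rho\lambda^{-2}=C\delta^{7/12}\lambda^{5k/6-2}.
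\end{equation}
Thus $N$ is bounded, and $|\na N|\leq C\delta\lambda^{-2}\leq C/\tau$.

\subsection{The function $u$ and the Ricci curvature}

By (\ref{evolu}) and (\ref{modified}),
\[
\p_tu-f\Delta u-(2\na f+X_H)\cdot\na u=f|N|^2 .
\]
The operator on the left is of the form $\p_t+P'$, with $P'$ as in Lemma \ref{lm:improve}. Take $m=1/5$ and $q'=2k-11/5$. By (\ref{N}), the $C^\alpha$ norm of the right-hand side is at most
\[
C\delta^2\rho^2\lambda^{-4}\leq C\delta\rho^{1/5}\lambda^{-11/5}=C\rho^{-m-2}\lambda^{q'}.
\]
On $\{\rho^2\geq c\tau\}$ we have $u=O(\delta)=O(\rho^{-m}\lambda^{q'})$, by (\ref{final}) and $|\vp_\cC|=1$. Lemma \ref{lm:improve} gives
\[
|u|+|\na u|+|\na^2u|\leq C\rho^{-11/5}\lambda^{2k-11/5}=C\delta^{11/12}\lambda^{k/6-11/5}.
\]
This is bounded because $k\geq14$. By (\ref{curv}) and (\ref{N}), $R$ and $\Ric^J$ are bounded, and $|\Ric|\leq C/\tau$. This proves (a) and (b), and completes the proof of Theorem \ref{th:sing}. Q.E.D.

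\end{document}
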